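\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\tO}{\widetilde{\mathcal{O}}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fa}{\mathfrak{a}}
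\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fy}{\mathfrak{y}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\HT}{\mathrm{HT}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\unr}{unr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\title[The Fontaine--Mazur conjecture in weight one]{The Fontaine--Mazur conjecture in weight one over totally real fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\keywords{Fontaine--Mazur conjecture, Hilbert modular forms of weight one}
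\subjclass[2010]{11F80, 11F33, 11F41}

\begin{abstract}
Let $F$ be a totally real field, $p$ a prime, and $\rho:G_F\to\GL_2(\overline\Q_p)$ a totally odd representation, ramified at finitely many places, such that the inertia groups above $p$ have finite image. We prove that $\rho$ has finite image, as predicted by Fontaine and Mazur. If $\rho$ is irreducible, it therefore comes from a Hilbert newform of parallel weight one. There is no hypothesis on the residual representation, on $p$, or on the decomposition of $p$ in $F$. We approximate $\rho$ by the Tate module of a modular abelian variety, and show by a relative form of Thorne's method of close approximation that all the refinements of $\rho$ occur in a Hida family. The resulting $p$-adic form is shown to be classical by means of the Hodge--Tate period map.
\end{abstract}

\maketitle
\tableofcontents

%======================================================================
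\section{Introduction}

\subsection{The weight one case}
Consider a $p$-adic representation of the Galois group of a number field which is ramified at finitely many places. Fontaine and Mazur conjectured that its image is finite as soon as the inertia groups above $p$ have finite image \cite[Conjecture~5a]{FM95}. By a theorem of Sen \cite{Sen73}, the local condition means that the representation is Hodge--Tate with all weights zero. In dimension two, over a totally real field $F$, an irreducible and totally odd representation of this kind should come from a Hilbert modular form of weight one. This is \cite[Conjecture~0.1]{PS16}.

Over $\Q$, the first cases were proved by Buzzard and Taylor \cite{BT99}. They were extended by Buzzard \cite{Buz03}, Calegari--Geraghty \cite{CG18} and Pan \cite{Pan22b}, whose theorem includes residually reducible representations. Over totally real fields, the method of Buzzard and Taylor was developed by Kassaei, Sasaki, Tian, Pilloni and Stroh \cite{Kas13,KST14,Pil17,PS16,Sas19}. Their theorems assume that the residual representation is irreducible and satisfies a Taylor--Wiles hypothesis.

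The residually reducible case over totally real fields has been studied for \emph{distinct} Hodge--Tate weights. For abelian fields there are the results of Skinner--Wiles \cite{SW99}, Pan \cite{Pan22a} and Dieulefait \cite{Die26}, and for general fields those of Thorne \cite{Tho26} and Dotto--Thorne \cite{DT26}. Dieulefait singles out the difficulty caused by a place above $p$ where the representation is split: one must show that a \emph{prescribed} local subcharacter occurs in a Hida family. His main theorem assumes that there is no such place. In weight one this difficulty cannot be avoided. The representation is potentially unramified at every place above $p$, and both Frobenius eigenvalues must be shown to occur, with multiplicity when they are equal. In this paper we do this, and we prove the conjecture.

\subsection{Setting}
Let $p$ be any prime, $F$ any totally real field, and
\[
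\rho:G_F\longrightarrow\GL_2(\overline\Q_p)
\]
a continuous representation. We impose three conditions.
\begin{itemize}
\item[(F)] $\rho$ is ramified at only finitely many places.
\item[(U)] $\rho(I_v)$ is finite for every $v\mid p$.
\item[(T)] $\rho$ is totally odd: $\det\rho$ takes the value $-1$ on every complex conjugation.
\end{itemize}

\subsection{The main theorem}

\begin{maintheorem}\label{thm:A}
Assume \textup{(F)}, \textup{(U)} and \textup{(T)}. Then $\rho$ has finite image. If $\rho$ is irreducible, it is attached to a cuspidal Hilbert newform of parallel weight one over $F$.
\end{maintheorem}

The residual representation may be reducible, or even trivial, and $p=2$ is allowed. The inertia groups away from $p$ are not assumed to have finite image. The second assertion follows from the first by the strong Artin conjecture for totally odd two-dimensional representations, whose proof was completed in \cite{PS16}. Our task is to prove the first.

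Several ideas in the proof are due to others. The use of Hensel's lemma to deduce modularity from a congruence modulo a high power of $p$ is Thorne's \cite{Tho26}. The congruence comes from a variant of Taylor's construction \cite{Tay02}; compare \cite[\S3]{Tho26}. Taylor--Wiles primes which work up to bounded error appear in \cite{Pan22a,NT23}, and patching along an ultrafilter in \cite{Sch18}. The passage from $p$-adic forms to classical forms follows the plan of \cite{BT99,CG18,PS16}.

The new point is to apply Hensel's lemma \emph{relative to the local deformation rings}. In \cite{Tho26} the required precision depends on the local representations. Here it depends only on the image of $\rho$. We may therefore make the local representations trivial to that precision by a base change, and then move along explicit paths from weight two to weight one, and from one refinement to another. We also give a short proof of the case of the classicality criterion of Pilloni and Stroh that we need.

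\begin{remark}
Condition (T) is used throughout, and we prove nothing about representations which are even at some real place. Nor do we treat locally split representations with distinct Hodge--Tate weights, which are the subject of the question of Greenberg discussed in \cite{Die26}.
\end{remark}

\subsection{Two applications of Theorem~\ref{thm:A}}
The first application is the Fontaine--Mazur conjecture for totally odd two-dimensional representations whose Hodge--Tate numbers coincide at each embedding (Corollary~\ref{cor:HT}). The second concerns Galois groups. Suppose that an infinite $p$-adic Lie extension of $F$ of dimension at most three has finitely many ramified places and finite inertia groups above $p$. Then some complex conjugation centralizes an open subgroup of its Galois group (Corollary~\ref{cor:Lie}).

\subsection{Strategy}
We suppose that $\rho$ has infinite image. The image is then large, and it determines an integer $N$. Over a totally real extension $L/F$ we find an ordinary Hilbert eigenform of weight two whose Galois representation is congruent to $\rho$ modulo $p^N$, and which has no new bad places.

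\medskip\noindent\textbf{Pro-modularity.} After patching, the part of the global deformation space which is congruent to $\rho$ modulo $p^N$ lies in a polydisc over the corresponding part of the local deformation space. A dimension count shows that the patched Hecke algebra fills the component through the point of weight two. Local paths then show that this component contains the finite scheme of all refinements of $\rho$ (Theorem~\ref{thm:promod}).

\medskip\noindent\textbf{Classicality.} It follows that the formal $q$-expansion attached to $\rho|_{G_L}$, with its full Euler factors at $p$, is a $p$-adic modular form of weight one. The operators $U_v$ extend it over an explicit open subset of the flag variety. The translates of this subset cover the flag variety, so the form is classical (Theorem~\ref{thm:class}). Hence $\rho$ has finite image, a contradiction.

\subsection{Organisation}
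Section~\ref{sec:approx} constructs the approximation. Section~\ref{sec:def} contains the local paths and the bound on the relative tangent space. Section~\ref{sec:hida} proves pro-modularity. Section~\ref{sec:class} contains the classicality criterion and the proof of Theorem~\ref{thm:A}, and Section~\ref{sec:app} the applications.

\subsection*{Notation}
We write $G_v$, $I_v$, $\varpi_v$ and $q_v$ for a decomposition group, its inertia subgroup, a uniformizer and the size of the residue field at a finite place $v$. The set of places above $p$ is $\Sigma_p$. Frobenius elements are arithmetic and correspond to uniformizers under class field theory. The unramified character sending $\Frob_v$ to $u$ is $\unr(u)$. We factor the cyclotomic character as $\varepsilon=\omega\eta$, where $\omega$ has finite order and $\eta$ takes values in $1+2p\Z_p$. We let $E/\Q_p$ be a finite extension with ring of integers $\cO$ and residue field $\F$. After conjugation and enlargement of $E$, we assume that $\rho$ takes values in $\GL_2(\cO)$ and that $E$ contains the eigenvalues of all elements of its image. Pontryagin duals are written $W^\vee$, and $B\langle t\rangle$ is the $p$-adic completion of $B[t]$.

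%======================================================================
\section{Approximation by abelian varieties}\label{sec:approx}

Until the end of Section~\ref{sec:class}, we assume that $\rho$ satisfies (F), (U) and (T) and has \emph{infinite} image.

\subsection{The image of $\rho$}

\begin{lemma}\label{lem:Lie}
The $\Q_p$-Lie algebra $\fg$ of $\rho(G_F)$ is semisimple, and its $E$-span is $\mathfrak{sl}_2(E)$. In particular $\det\rho$ has finite order.
\end{lemma}

\begin{proof}
A continuous homomorphism from an open subgroup of $\rho(G_F)$ to $\Z_p$ is unramified away from $p$, as is every $\Z_p$-extension, and it is unramified at $p$ by (U). It is trivial by the finiteness of class numbers. Hence $\fg=[\fg,\fg]$. The $E$-span of $\fg$ is a nonzero perfect subalgebra of $\mathfrak{gl}_2(E)$, so it is $\mathfrak{sl}_2(E)$. The radical of $\fg$ spans a solvable ideal of $\mathfrak{sl}_2(E)$, so it is zero.
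\end{proof}

The character $\omega^{-1}\det\rho$ is totally even. Replacing $F$ by the totally real field which it cuts out, we assume that $\det\rho=\omega$.

By Lemma~\ref{lem:Lie}, every open subgroup of $\rho(G_F)$ has open closed commutator subgroup. In particular $\rho(G_{F(\mu_{p^\infty})})$ is open, and so is its closed commutator subgroup, which we call $\cG$. Fix $h_0\in\cG$ with distinct eigenvalues $\alpha_0,\beta_0$. Put $\fa=\mathfrak{sl}_2(\cO)$, with the adjoint action of $G_F$.

\begin{lemma}\label{lem:c}
There is an integer $c\geq1$ with the following properties.
\begin{enumerate}
\item $p^c$ is divisible by $\alpha_0-\beta_0$ and kills the torsion of the rank one module $\fa/(h_0-1)\fa$.
\item Let $L/F$ be finite with $\rho(G_{L(\mu_{p^\infty})})\supset\cG$, let $m\geq1$ and $W=\fa/p^m\fa$. Let $\phi\in H^1(G_L,W^\vee(1))$ satisfy $p^c\phi\neq0$. Then there is $\sigma\in G_{L(\mu_{p^\infty})}$ with $\rho(\sigma)=h_0$ and $\phi(\sigma)\notin(\sigma-1)W^\vee(1)$.
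\end{enumerate}
\end{lemma}

\begin{proof}
Only (2) needs proof. Here ``bounded'' means independently of $L$ and $m$. There are finitely many possibilities for $\cG_L=\rho(G_{L(\mu_{p^\infty})})$. For each of them, $H^0$ and $H^1$ with coefficients in $\fa\otimes E$ vanish, by Lazard's comparison with Lie algebra cohomology \cite{Laz65} and Whitehead's lemma. The cohomology of $\cG_L$ in a lattice is finitely generated. So $H^0(\cG_L,W^\vee)$ and $H^1(\cG_L,W^\vee)$ have bounded exponent. Put $H=\ker\rho\cap G_{L(\mu_{p^\infty})}$. By inflation and restriction, the kernel of $H^1(G_L,W^\vee(1))\to\Hom(H,W^\vee(1))$ has bounded exponent.

Suppose that no $\sigma$ as in (2) exists for $\phi$. The elements of $G_{L(\mu_{p^\infty})}$ above $h_0$ form a coset of $H$, so $\phi(H)\subset(h_0-1)W^\vee(1)$. Hence $\phi(H)$ annihilates the $\cO$-multiples of the nonzero $h_0$-invariant element $2h_0-\tr h_0$ of $\fa$. Being stable under $\cG$, it annihilates the $\cO[\cG]$-module which this element generates. That module has finite index in $\fa$, by Lemma~\ref{lem:Lie}. So $\phi(H)$, and therefore $\phi$, is killed by a bounded power of $p$.
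\end{proof}

We fix such a $c$ and put
\[
C=4c,\qquad N=2C+1.
\]

\subsection{A congruence with a form of weight two}
We use the following theorem of Moret-Bailly \cite[Th\'eor\`eme~1.3]{MB89}. Let $K$ be a number field. Let $\mathcal Y\to\Spec\cO_K$ be surjective, separated and of finite type, with $\mathcal Y$ irreducible and $\mathcal Y_K$ geometrically irreducible. Let $\Sigma$ be a finite set of places containing the infinite ones, and let $v_0\notin\Sigma$ be a further place. For $v\in\Sigma$ let $K'_v/K_v$ be a finite Galois extension, and $\Omega_v\subset\mathcal Y(K'_v)$ a nonempty open Galois-stable set of smooth points. Then there is a point of $\mathcal Y(\overline K)$, integral outside $\Sigma\cup\{v_0\}$, all of whose conjugates lie in $\Omega_v$ for each $v\in\Sigma$.

\begin{proposition}\label{prop:approx}
There are a totally real extension $L/F$, of even degree $d$ over $\Q$, and a cuspidal automorphic representation $\pi$ of $\GL_2(\A_L)$, of parallel weight two and trivial central character, whose Galois representation $\rho_1:G_L\to\GL_2(\cO)$ has the following properties. Let $\Sigma_{\mathrm{st}}$ be the set of places of $L$ at which $\rho(I_v)$ is infinite.
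\begin{enumerate}
\item $\rho(G_{L(\mu_{p^\infty})})\supset\cG$.
\item On $G_L$ we have $\rho_1\equiv\rho$ and $\eta\equiv1$ modulo $p^{N+c}$.
\item $\rho|_{G_L}$ and $\pi$ are unramified at the finite places outside $\Sigma_{\mathrm{st}}$. For $v\in\Sigma_p\cup\Sigma_{\mathrm{st}}$, the representation $\rho|_{G_v}$ is trivial modulo $p^{N+c}$; in particular $\omega|_{G_v}=1$.
\item For $v\in\Sigma_{\mathrm{st}}$, $\rho_1|_{G_v}$ is a non-split extension of $1$ by $\varepsilon$, and $\pi_v$ is the Steinberg representation.
\item For $v\in\Sigma_p$, $\pi$ is ordinary at $v$, and $\rho_1|_{G_v}$ is an extension of $\unr(\nu_v)$ by $\varepsilon\unr(\nu_v)^{-1}$ with $\nu_v^2\neq1$. Moreover $[L_v:\Q_p]\leq q_v$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $K$ be a layer of the cyclotomic $\Z_p$-extension of $F$ over which $\eta\equiv1\bmod p^{N+c}$. Then $\det\rho\equiv\varepsilon\bmod p^{N+c}$ on $G_K$. Let $S_0$ be the set of places of $K$ which lie above $p$ or at which $\rho(I_v)$ is infinite. Choose a totally real field $M\neq\Q$ with a prime $\lambda$ such that $M_\lambda=E$. Choose an elliptic curve $A_0/\Q$ with complex multiplication. Choose a prime $\ell\geq7$, split completely in $M$ and not below $S_0$, such that $A_0[\ell]$ is absolutely irreducible over $K(\zeta_\ell)$. Let $\mathfrak l\mid\ell$ be a prime of $M$.

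Consider abelian varieties $A$ with real multiplication by $\cO_M$, polarized by the polarization module of $A_0\otimes_\Z\cO_M$. Let $X/K$ classify such $A$ together with isomorphisms
\[
T_\lambda A/p^{N+c}\simeq\rho\bmod p^{N+c},\qquad A[\mathfrak l]\simeq A_0[\ell]
\]
which respect the alternating pairings. As in \cite{Tay02}, $X$ is a twist of a connected Hilbert modular variety. It is smooth and geometrically irreducible, of dimension $[M:\Q]\geq2$.

At a real place $v$, put $\Omega_v=X(\mathbb R)$. This set is not empty. Indeed, by (T), the image of complex conjugation under $\rho$ is conjugate under $\SL_2(\cO)$ to a matrix $\mat1b0{-1}$. Modulo $p^{N+c}$ we may take $b\in\cO_M$. The lattice $\cO_M+\cO_M(b/2+i)\subset M\otimes\C$ then defines a real point. At $v\in S_0$, let $\Omega_v$ be the set of points with potentially good ordinary reduction if $v\mid p$, and with potentially toric reduction otherwise. These sets are open. They are nonempty over a suitable finite Galois extension of $K_v$, as one sees by tensoring an elliptic curve with $\cO_M$.

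We must avoid creating other bad places. The coarse moduli scheme without level structure has a minimal compactification which is projective over $\Z$, with boundary finite over $\Z$ \cite{Cha90,DP94}. Let $\mathcal X$ be the normalization in $X$ of its base change to $\cO_K$, and let $Z\subset\mathcal X$ be the preimage of the boundary. A point has potentially good reduction exactly when its reduction is not in $Z$. Fix a finite place $v_0\notin S_0$ and a projective embedding of $\mathcal X$. By Bertini's theorem and weak approximation, there is a hypersurface over $K$, of large degree, such that:
\begin{itemize}
\item its intersection $Y$ with $X$ is smooth and geometrically irreducible;
\item it meets each $\Omega_v$;
\item its reduction at $v_0$ misses the finite set of points of $Z$ above $v_0$.
\end{itemize}
Let $\mathcal Y$ be the complement of $Z$ in the closure of $Y$ in $\mathcal X$. It surjects onto $\Spec\cO_K$, because the fibres of the closure have positive dimension. By the third condition, \emph{every} point of $Y(\overline K)$ has potentially good reduction above $v_0$.

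Let $K'/K$ be the finite Galois extension cut out by $A_0[\ell]$ and by the Frattini quotient of $\rho(G_K)$. By the Lang--Weil estimates and Hensel's lemma, $\mathcal Y(\cO_{K_v})\neq\emptyset$ for almost all $v$. Choose finitely many further such places whose Frobenius elements meet every conjugacy class of $\Gal(K'/K)$, and put $\Omega_v=\mathcal Y(\cO_{K_v})$ at these places. Moret-Bailly's theorem gives an abelian variety $A$ over a totally real field $L$ which is linearly disjoint from $K'$ over $K$. It has the prescribed potential reduction above $S_0$, and potentially good reduction elsewhere.

We may enlarge $L$, keeping it totally real and disjoint from $K'$, with prescribed completions at finitely many places. In this way we arrange that $d$ is even, that $A$ is semistable, that the assertions on $\rho$ in (3) hold, and that $[L_v:\Q_p]\leq q_v$ for $v\mid p$. The last condition is achieved by making the residue degree large. Disjointness gives $\rho(G_L)=\rho(G_K)$, and (1) follows by taking commutators.

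The representation $V_{\mathfrak l}A$ has determinant the cyclotomic character and is Barsotti--Tate above $\ell\geq7$. Its reduction $A_0[\ell]$ is modular, and absolutely irreducible over $L(\zeta_\ell)$. Such a representation is modular, by the theorem of Kisin \cite{Kis09} in the form \cite[Th\'eor\`eme~3.2.2]{BD14}. This gives $\pi$, and we take $\rho_1=T_\lambda A$. For $v\in\Sigma_{\mathrm{st}}$, $\rho_1|_{G_v}$ has the form stated in (4) up to a quadratic twist, and the twist is trivial by (2) and (3). For $v\mid p$, $\nu_v$ is a Weil number of weight one, so $\nu_v^2\neq1$. The assertions on $\pi$ follow from local--global compatibility \cite{Car86}.
\end{proof}

%======================================================================
\section{Deformation rings}\label{sec:def}

From now on we work over $L$. Choose a place $v_a\notin\Sigma_p\cup\Sigma_{\mathrm{st}}$ such that no nontrivial root of unity of degree at most two over $L$ is congruent to $1$ at a place above $v_a$. Put $S=\Sigma_p\cup\Sigma_{\mathrm{st}}\cup\{v_a\}$. Let $\Gamma$ be the Galois group of the cyclotomic $\Z_p$-extension of $L$, let $\Lambda=\cO[[\Gamma]]$, and let $\psi:G_L\to\Lambda^\times$ be the tautological character. We write $\bar\rho:G_L\to\GL_2(\F)$ for the reduction of $\rho$, without semisimplification.

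\subsection{Local rings and paths}
For $v\in S\setminus\Sigma_p$, let $R_v$ be the $\Lambda$-algebra which classifies liftings $r_v$ of $\bar\rho|_{G_v}$ with determinant $\psi\varepsilon$. For $v\in\Sigma_p$, let $R_v$ classify such a lifting together with a lift $u_v$ of $1\in\F$, subject to
\begin{equation}\label{eq:ord}
\big(r_v(\sigma)-\chi_1(\sigma)\big)\big(r_v(\tau)-\chi_2(\tau)\big)=0\qquad(\sigma,\tau\in G_v),
\end{equation}
where $\chi_2=\unr(u_v)$ and $\chi_1=\psi\varepsilon\chi_2^{-1}$. Let $R_\loc$ be the completed tensor product of the $R_v$ over $\Lambda$.

Call an $\cO$-point of $R_\loc$ \emph{generic} if $H^2(G_v,\mathrm{ad}^0r_v\otimes E)=0$ for $v\in S\setminus\Sigma_p$, and $\chi_1\chi_2^{-1}\notin\{1,\varepsilon\}$ for $v\in\Sigma_p$.

\begin{lemma}\label{lem:reg}
At a generic point, $R_\loc[1/p]$ is regular of dimension $1+3|S|+d$.
\end{lemma}

\begin{proof}
The completed local ring classifies deformations to Artinian local $E$-algebras $A$. For $v\nmid p$ the problem is unobstructed over $\Lambda$, of relative dimension $3$. For $v\mid p$, since $\chi_1\neq\chi_2$, condition \eqref{eq:ord} says that $r_v$ has a stable line with character $\chi_1$, and this line is unique. So a deformation consists of a line, an element $u_v$, and a cocycle with values in $A(\chi_1\chi_2^{-1})$. As $H^0$ and $H^2$ vanish, the cocycles form a free module of rank $1+[L_v:\Q_p]$, compatibly with base change. The problem is thus formally smooth over $\Lambda$, of relative dimension $3+[L_v:\Q_p]$.
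\end{proof}

We need three points of $R_\loc$.
\begin{itemize}
\item The $\cO$-point $y$ is given by $\psi=1$, $r_v=\rho_1|_{G_v}$ and $u_v=\nu_v$. It is generic, by Proposition~\ref{prop:approx} and by purity at $v_a$.
\item The $\cO$-point $x$ is given by $\psi=\eta^{-1}$, $r_v=\rho|_{G_v}$, and a choice of eigenvalue $u_v$ of $\rho(\Frob_v)$ for each $v\mid p$.
\item The point $\tilde x$ has the same $\psi$ and $r_v$ as $x$. It takes values in the finite flat $\cO$-algebra
\[
\tO=\bigotimes_{v\mid p}\cO[Z_v]\big/\det\big(Z_v-p^{-N}(\rho(\Frob_v)-1)\big),
\]
and $u_v=1+p^NZ_v$.
\end{itemize}
Thus $\tilde x$ is the universal choice of Frobenius eigenvalues. It satisfies \eqref{eq:ord} by the Cayley--Hamilton theorem. The ring $\tO$ need not be reduced.

A \emph{near point} is an $\cO$-algebra map $z:R_\loc\to B$, with $B$ $p$-adically complete and $p$-torsion free, such that $z\equiv x\bmod p^NB$. Continuous data $(\psi,r_v,u_v)$ over $B$ which satisfy the conditions above and are congruent to those of $x$ define such a map, because modulo each power of $p$ they take values in a finite local subring. The points $y$ and $\tilde x$ are near. A \emph{specialization} of $z$ is its composite with a map $B\to B'$ of such algebras.

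\begin{lemma}\label{lem:paths}
Let $\mathcal C$ be a class of near points which is stable under specialization and satisfies the following conditions.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $B$ is a domain and $z:R_\loc\to B$ specializes to a generic $\cO$-point in $\mathcal C$, then $z\in\mathcal C$.
\item If $B\to\prod_iB_i$ is injective and the specialization of $z$ to each $B_i$ is in $\mathcal C$, then $z\in\mathcal C$.
\end{enumerate}
If $y\in\mathcal C$, then $\tilde x\in\mathcal C$.
\end{lemma}

\begin{proof}
We use three paths over $\cO\langle t\rangle$, each running from $t=1$ to $t=0$. Any two elements of $\SL_2(\cO)$ are joined by an element of $\SL_2(\cO[t])$, since $\SL_2(\cO)$ is generated by elementary matrices. For a scalar or matrix $k\equiv1\bmod p^N$ we put $k^t=\exp(t\log k)$. Note that $\eta^{t/2}\equiv1\bmod p^N$.

For $v\mid p$ write $\rho_1|_{G_v}=\gamma_v\mat{\eta\unr(\nu_v)^{-1}}{b_v}{0}{\unr(\nu_v)}\gamma_v^{-1}$ with $\gamma_v\in\SL_2(\cO)$. The middle factor is trivial modulo $p^N$. The first path replaces each $b_v$ by $tb_v$. Its endpoint is generic, and lies in $\mathcal C$ by (a).

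For the second path, choose signs $\delta_v=\pm1$ for $v\mid p$. Take $\psi=\eta^{t-1}$, and $r_v=\rho_1|_{G_v}\otimes\eta^{(t-1)/2}$ for $v\nmid p$. For $v\mid p$ take
\[
u_v=\nu_v^{\,t+\delta_v(1-t)},\qquad r_v=\gamma_v(t)\diag\big(\eta^t\unr(u_v)^{-1},\unr(u_v)\big)\gamma_v(t)^{-1}.
\]
Here $\gamma_v(1)=\gamma_v$, and $\gamma_v(0)$ is $1$ if $\delta_v=1$ and $\mat01{-1}0$ if $\delta_v=-1$. The endpoint $z_\delta$ is generic and lies in $\mathcal C$. At $v\mid p$ it is unramified, with Frobenius $\diag(\nu_v^{-1},\nu_v)$ and $u_v=\nu_v^{\delta_v}$.

On the third path, $\psi=\eta^{-1}$. At $v_a$ and at each $v\mid p$, the representations given by $z_\delta$ and by $\rho$ are unramified. Their Frobenius matrices are $\rho(\Frob_v)k_v$ and $\rho(\Frob_v)$, where $k_v\in\SL_2(\cO)$ is trivial modulo $p^N$. We join them by $\Phi_v(t)=\rho(\Frob_v)k_v^t$. At $v\in\Sigma_{\mathrm{st}}$, both representations have infinite inertia and determinant $1$, and are trivial modulo $p^N$. So both have the form $\eta^{-1/2}\gamma\mat{\eta}{b}{0}{1}\gamma^{-1}$, with $\gamma\in\SL_2(\cO)$ and $b\in p^NZ^1(G_v,\cO(1))$. We join the two cocycles linearly, and the two matrices $\gamma$ as above. Finally put
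\[
B=\cO\langle t\rangle[Z_v:v\mid p]\big/\big(\det(Z_v-p^{-N}(\Phi_v(t)-1))\big)_{v\mid p},\qquad u_v=1+p^NZ_v.
\]
This gives a near point $z:R_\loc\to B$ whose fibre at $t=0$ is $\tilde x$. The algebra $B$ is free of rank $2^{|\Sigma_p|}$ over $\cO\langle t\rangle$. After inverting $p$, its fibre at $t=1$ consists of the $2^{|\Sigma_p|}$ distinct points $z_\delta$. Hence $B$ is reduced, and each of its irreducible components contains some $z_\delta$. By (a) and (b) we get $z\in\mathcal C$, and so $\tilde x\in\mathcal C$.
\end{proof}

\subsection{Taylor--Wiles primes}
Put $W=\fa/p^{3c+1}\fa$. Let $e$ be the number of classes $\phi\in H^1(G_{L,S},W^\vee(1))$ with $p^c\phi\neq0$. By Lemma~\ref{lem:c} and the Chebotarev density theorem, for every $n\geq N$ there is a set $Q_n$ of $e$ places outside $S$ such that:
\begin{enumerate}[label=(Q\arabic*)]
\item\label{Q1} $q_w\equiv1$ and $\rho(\Frob_w)\equiv h_0$ modulo $p^n$ for $w\in Q_n$;
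\item\label{Q2} every class in $H^1(G_{L,S},W^\vee(1))$ which is trivial at all $w\in Q_n$ is killed by $p^c$.
\end{enumerate}
Let $\alpha_w,\beta_w$ be the eigenvalues of $\rho(\Frob_w)$. Their difference has the same valuation as $\alpha_0-\beta_0$, so it divides $p^c$.

Let $R_n$ be the complete local $\Lambda$-algebra which classifies the following data:
\begin{itemize}
\item a lifting $r$ of $\bar\rho$ to $G_{L,S\cup Q_n}$, with determinant $\psi\varepsilon$;
\item matrices $\xi_v$ lifting the identity for $v\in S$, and elements $u_v$ for $v\mid p$, such that the $\xi_v^{-1}r|_{G_v}\xi_v$ and the $u_v$ define a point of $R_\loc$;
\item for $w\in Q_n$, a character $\chi_w$ of $G_w$ lifting the reduction of $\unr(\alpha_w)$, such that
\begin{equation}\label{eq:TW}
\tr r|_{G_w}=\chi_w+\psi\varepsilon\chi_w^{-1}.
\end{equation}
\end{itemize}
We do not divide by conjugation, so $R_n$ exists with no hypothesis on $\bar\rho$. It is an $R_\loc$-algebra. Its number of topological generators is bounded independently of $n$, because $|Q_n|=e$.

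Taking $r=\rho$, $\xi_v=1$ and $\chi_w=\unr(\alpha_w)$ extends $x$ and $\tilde x$ to points $x_n$ and $\tilde x_n$ of $R_n$. By Hensel's lemma and Proposition~\ref{prop:approx}(2), $\rho_1(\Frob_w)$ has an eigenvalue $\alpha'_w\equiv\alpha_w\bmod p^N$. Taking $r=\rho_1$, $\xi_v=1$ and $\chi_w=\unr(\alpha'_w)$ extends $y$ to a point $y_n$. Both $y_n$ and $\tilde x_n$ are congruent to $x_n$ modulo $p^N$.

\subsection{The relative tangent space}
Put $\fp=\ker x$, $\fp_n=\ker x_n$, and
\[
\Omega_n=\fp_n/(\fp_n^2+\fp R_n),\qquad g=e-d+|S|+3.
\]

\begin{proposition}\label{prop:tangent}
The $\cO$-module $p^C\Omega_n$ is generated by $g$ elements.
\end{proposition}

\begin{proof}
For a finitely generated $\cO$-module $H$, let $\mu_a(H)$ be the minimal number of generators of $p^aH$. This number does not increase on passing to submodules or quotients, and it equals $\mu_a(H/p^{a+1}H)$. If $H'\subset H$, then $\mu_{a+b}(H)\leq\mu_a(H')+\mu_b(H/H')$.

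Write $G=G_{L,S\cup Q_n}$. Let $H^i_S$ denote the cohomology of the mapping fibre of the restriction map on continuous cochains, $C^\bullet(G,-)\to\bigoplus_{v\in S}C^\bullet(G_v,-)$. Consider
\[
H^2_S(W)\longrightarrow\bigoplus_{w\in Q_n\text{ or }w\mid\infty}H^2(G_w,W).
\]
For $w\in Q_n$, local duality and \ref{Q1} give $H^2(G_w,W)\simeq W/(h_0-1)W$. The terms at infinity are killed by $p$. So $\mu_c$ of the target is at most $e$.

The kernel is an extension of the group of everywhere locally trivial classes in $H^2(G,W)$ by the cokernel of $H^1(G,W)\to\bigoplus_{v\in S}H^1(G_v,W)$. By Poitou--Tate duality, both groups are dual to subquotients of the group of classes in $H^1(G,W^\vee(1))$ which are trivial at $Q_n$. Such classes are unramified at $Q_n$, so they are killed by $p^c$, by \ref{Q2}. Thus $\mu_{3c}(H^2_S(W))\leq e$. Since $H^2_S(\fa)/p^{3c+1}$ embeds in $H^2_S(W)$, we obtain $\mu_{3c}(H^2_S(\fa))\leq e$.

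Let $h^i$ be the rank of $H^i_S(\fa)$. Neither $\fa$ nor $\fa(1)$ has nonzero invariants, so $h^i=0$ for $i\neq1,2$. By (T), the global and local Euler characteristic formulas give $h^2-h^1=-2d+3d=d$. The Pontryagin dual of $H^1_S(\fa\otimes E/\cO)$ is isomorphic to $\cO^{h^1}\oplus H^2_S(\fa)_{\mathrm{tors}}$. Therefore
\[
\mu_{3c}\big(H^1_S(\fa\otimes E/\cO)^\vee\big)\leq h^1+(e-h^2)=e-d.
\]

An element of $\Hom_\cO(\Omega_n,E/\cO)$ is a first order deformation of $x_n$ which is constant on $R_\loc$. It consists of a cocycle $\phi\in Z^1(G,\fa\otimes E/\cO)$, matrices $b_v\in M_2(E/\cO)$ with coboundary $\phi|_{G_v}$ for $v\in S$, and deformations of the $\chi_w$. If $\phi=0$, then \eqref{eq:TW}, applied to the Frobenius lifts in $G_w$, shows that the deformation of $\chi_w$ is killed by $\alpha_w-\beta_w$. So forgetting the $\chi_w$ has kernel killed by $p^c$. The traces of the $b_v$ lie in $(E/\cO)^{|S|}$. The pairs $(\phi,(b_v))$ for which these traces vanish are the $1$-cocycles of the mapping fibre, and the coboundaries form a quotient of $(E/\cO)^3$. Altogether $\mu_{4c}(\Omega_n)\leq(e-d)+|S|+3$.
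\end{proof}

For $h$ large and independent of $n$, we can therefore choose surjections
\[
P=R_\loc[[X_1,\dots,X_h]]\longrightarrow R_n
\]
such that all the $X_i$ map into $\fp_n$ and $X_1,\dots,X_g$ generate $p^C\Omega_n$. For $g<i\leq h$, the kernel contains an element
\begin{equation}\label{eq:f}
f_{i,n}\in p^CX_i+\sum_{j\leq g}\cO X_j+\fp P+(X_1,\dots,X_h)^2.
\end{equation}

%======================================================================
\section{Hida families and pro-modularity}\label{sec:hida}

\subsection{Hecke algebras}
Let $D$ be the quaternion algebra over $L$ whose ramification set is the set of infinite places. For $w\in Q_n$ let $\Delta_w$ be the maximal $p$-quotient of the multiplicative group of the residue field, and put $\Delta_n=\prod_w\Delta_w$. Define a level $U=\prod_vU(v)$ as follows.
\begin{itemize}
\item For $v\in S\setminus\Sigma_p$, $U(v)$ is the principal congruence subgroup of level $v$.
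\item For $w\in Q_n$, $U(w)$ consists of the elements of the Iwahori subgroup whose two diagonal entries have the same image in $\Delta_w$.
\item For $v\mid p$, $U(v)$ consists of the matrices which are upper triangular modulo a large power of $v$.
\item Elsewhere $U(v)$ is maximal.
\end{itemize}
For $j\geq0$ put $\Lambda_j=\cO[\Gamma/\Gamma^{p^j}]$. Consider the functions $D^\times\backslash(D\otimes\A_L^\infty)^\times\to\Lambda_j$ with central character $\psi$, on which $U$ acts through $\psi$ applied to the lower right entry at $p$. Let $M_{n,j}$ be their ordinary part. It does not depend on the power of $v$ chosen above $p$, once this power is divisible by the conductor of $\psi$ over $\Lambda_j$ \cite{Hid88}. By the choice of $v_a$, all stabilizers are central, even at Iwahori level at $Q_n$. Hence $M_{n,j}$ is free over $\Lambda_j[\Delta_n]$, compatibly in $j$, and $\varprojlim_jM_{n,j}$ is finite free over $\Lambda[\Delta_n]$.

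Let $\mathcal H_n$ be the polynomial algebra over $\Lambda[\Delta_n]$ on the Hecke operators $T_w$ for $w\notin S\cup Q_n$, and $U_w$ for $w\in\Sigma_p\cup Q_n$. It maps to $R_n$ by
\[
T_w\mapsto\tr r(\Frob_w),\qquad U_v\mapsto u_v\quad(v\mid p),\qquad U_w\mapsto\chi_w(\varpi_w)\quad(w\in Q_n),
\]
with $\Delta_w$ acting through $\chi_w$. By the Jacquet--Langlands correspondence applied to $\pi$, the character $\mathcal H_n\to\cO$ given by $y_n$ occurs in $M_{n,0}$. Let $M_n$ be the localization of $\varprojlim_jM_{n,j}$ at the corresponding maximal ideal, and let $\T_n$ be the image of $\mathcal H_n$ in its endomorphisms. This is a local ring, finite over $\Lambda$. We use the following properties.
\begin{enumerate}[label=(H\arabic*)]
\item\label{H1} $M_n$ is free over $\Lambda[\Delta_n]$, and it has a quotient isomorphic to $\cO$ on which $\T_n$ acts through $y_n$.
\item\label{H2} There is a continuous pseudo-representation $t_n:G_{L,S\cup Q_n}\to\T_n$ with determinant $\psi\varepsilon$ and $t_n(\Frob_w)=T_w$.
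\item\label{H3} For $v\mid p$, with $\chi_2=\unr(U_v)$ and $\chi_1=\psi\varepsilon\chi_2^{-1}$, we have
\[
t_n\big((\sigma-\chi_1(\sigma))(\tau-\chi_2(\tau))\gamma\big)=0\qquad(\sigma,\tau\in G_v,\ \gamma\in G_L).
\]
\item\label{H4} For $w\in Q_n$, $t_n$ satisfies \eqref{eq:TW} for the character $\chi_w$ defined by $U_w$ and $\Delta_w$.
\item\label{H5} The number of topological generators of $\T_n$ is bounded independently of $n$.
\end{enumerate}
Properties \ref{H2}--\ref{H4} can be checked on each automorphic representation which contributes to some $M_{n,j}$. The one-dimensional ones do not contribute, since they are not ordinary. Then \ref{H3} is \cite[Theorem~2]{Wil88}. Property \ref{H4} is local--global compatibility at $w$, together with the Cayley--Hamilton theorem on the Jacquet module.

For \ref{H5}, note that the product of the Galois representations in question has pro-$p$ image on $\ker\bar\rho$ and is unramified outside $S\cup Q_n$. Its image therefore has a bounded number of topological generators. By the trace identities for $2\times2$ matrices, all traces lie in the $\Lambda$-algebra generated by the traces of products of distinct generators.

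Put
\[
\T_n^\square=R_n\otimes_{\mathcal H_n}\T_n.
\]
This is a quotient of $R_n$, and hence of $P$. The point $y_n$ factors through it.

\subsection{Passage to the limit}
Fix a nonprincipal ultrafilter on the integers $n\geq N$. ``Most $n$'' means all $n$ in some member of it, and all limits and ultraproducts are taken along it. Let $P'$ be a complete Noetherian local ring with finite residue field. Every sequence in $P'$ has a limit. For quotients $P'/J_n$, let $J$ be the ideal of limits of sequences $a_n\in J_n$, and call $P'/J$ their limit. For each $k$ we have $J+\fm^k=J_n+\fm^k$ for most $n$.

Let $\T_\infty^\square$ be the limit of the quotients $\T_n^\square$ of $P$. It has the point $y_\infty=\lim y_n$. By \ref{H5}, we can write all the $\T_n$ as quotients of one ring $\cO[[Y_1,\dots,Y_b]]$, with the $Y_i$ mapping into $\ker y_n$. Let $\T_\infty$ be their limit, and let $\cT$ be the completed local ring of $\T_\infty$ at the prime $(Y_1,\dots,Y_b)$. Its residue field is $E$.

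\begin{lemma}\label{lem:depth}
$\dim\cT\geq e+1$.
\end{lemma}

\begin{proof}
Write $\Lambda[\Delta_n]$ as a quotient of $\Lambda_\infty=\cO[[s_0,\dots,s_e]]$, by sending the $1+s_i$ to generators of $\Gamma$ and of the $\Delta_w$. By \ref{Q1} and \ref{H1}, for each $k$ the module $M_n/\fm_{\Lambda_\infty}^kM_n$ is free over $\Lambda_\infty/\fm_{\Lambda_\infty}^k$ for large $n$. The ultraproduct of these modules is free as well. Let $M_\infty$ be the inverse limit over $k$ of the ultraproducts. It is the completion of a free $\Lambda_\infty$-module, so it is flat.

Let $\T^\natural$ be the maximal $p$-adically separated quotient of the ultraproduct of the $\T_n$. It acts on $M_\infty$. Put $\fy=(Y_1,\dots,Y_b)\T^\natural$. The quotient $\T^\natural/\fy^k$ is spanned over $\cO$ by finitely many monomials, and modulo every power of $p$ it agrees with $\T_\infty/(Y_1,\dots,Y_b)^k$. So $\fy$ is prime, and $\T^\natural_\fy$ is a local ring with finitely generated maximal ideal and completion $\cT$.

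By \ref{H1}, $M_\infty$ surjects onto $\T^\natural/\fy=\cO$. Hence $M=(M_\infty)_\fy$ satisfies $M\neq\fy M$. By flatness, $s_0,\dots,s_e\in\fy$ is a regular sequence on $M$.

Let $a_1,\dots,a_u\in\fy$ map to a system of parameters of $\cT$. By Nakayama's lemma, the ideal which they generate in $\T^\natural_\fy$ contains a power of $\fy$. Hence each $s_i$ acts nilpotently on the Koszul cohomology $H^i(a_1,\dots,a_u;M')$ of every module $M'$. Induction on the length of the regular sequence now gives $H^i(a_1,\dots,a_u;M)=0$ for $i\leq e$. But $H^u(a_1,\dots,a_u;M)=M/(a_1,\dots,a_u)M\neq0$. So $u\geq e+1$.
\end{proof}

\begin{lemma}\label{lem:frame}
The local ring of $\T_\infty^\square$ at $\ker y_\infty$ has dimension at least $e+4+4|S|$.
\end{lemma}

\begin{proof}
The limit of the $t_n$ is a pseudo-representation $t_\infty$ of the abstract group $\mathbf G=\prod_nG_L$, with values in $\T_\infty$. Modulo the $Y_i$ it is the trace of the absolutely irreducible representation $(\sigma_n)\mapsto\lim\rho_1(\sigma_n)$. By \cite{Nys96,Rou96}, this representation lifts to $r_0:\mathbf G\to\GL_2(\cT)$ with trace $t_\infty$. The image of $r_0$ spans the matrix algebra. So \ref{H3} and \ref{H4} show that $r_0$ satisfies the limits of \eqref{eq:ord} and \eqref{eq:TW}.

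Let $\cT'$ be the power series ring over $\cT$ in $3+4|S|$ variables. We regard these as coordinates of a matrix $\xi$ in the formal group of $\SL_2$, and of matrices $\xi_v$, $v\in S$, in the formal group of $\GL_2$. Put $r=\xi r_0\xi^{-1}$. Choose $\gamma_1,\dots,\gamma_4\in G_L$ such that the $\rho_1(\gamma_i)$ form a basis of $M_2(E)$. If $e_1,\dots,e_4\in M_2(\cT')$ is the basis dual to the $r(\gamma_i)$ for the trace pairing, then
\begin{equation}\label{eq:recover}
r(\sigma)=\sum_it_\infty(\sigma\gamma_i)e_i.
\end{equation}

Fix $k\geq1$. Let $B\subset\cT'/\fm_{\cT'}^k$ be the $\cO$-algebra generated by the image of $\T_\infty$ and the entries of $r(\mathbf G)$ and of the $\xi_v$. By \eqref{eq:recover} these generators lie in a finitely generated $\cO$-module, and modulo the nilradical they lie in $\cO$. So $B$ is a finite local $\cO$-algebra with residue field $\F$.

Now fix $m$. Modulo $p^mM_2(B)$, the right side of \eqref{eq:recover} depends only on the images of the $t_\infty(\sigma\gamma_i)$ in a sufficiently large finite quotient of $\T_\infty$. For most $n$, this is also a quotient of $\T_n$. So \eqref{eq:recover}, with $t_n$ in place of $t_\infty$, defines a continuous function $r_n$ on $G_{L,S\cup Q_n}$. For most $n$, $r_n$ is a lifting of $\bar\rho$ to $\GL_2(B/p^m)$ with determinant $\psi\varepsilon$ and trace $t_n$, and it satisfies \eqref{eq:ord} and \eqref{eq:TW}. Indeed, if one of these conditions failed for most $n$, the elements at which it fails would form elements of $\mathbf G$ at which it fails for $r$.

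Together with the $\xi_v$, this gives maps $\T_n^\square\to B/p^m$ for most $n$. Taking the limit in $n$, and then in $m$, we obtain a map $\T^\square_\infty\to B$ which lifts $y_\infty$. Its image contains the $Y_i$ and the entries of the $r(\gamma_i)$ and of the $\xi_v$. These elements generate $\cT'/\fm_{\cT'}^k$ over $E$, because no nonzero element of $\mathfrak{sl}_2(E)$ commutes with all the $\rho_1(\gamma_i)$. Thus the local ring in the statement surjects onto $\cT'/\fm_{\cT'}^k$ for every $k$. Its dimension is therefore at least $\dim\cT'$, and we conclude by Lemma~\ref{lem:depth}.
\end{proof}

\subsection{Pro-modularity}

\begin{theorem}\label{thm:promod}
Let $m\geq1$. For most $n$, the character $\mathcal H_n\to\tO/p^m$ defined by $\tilde x_n$ factors through $\T_n$.
\end{theorem}

\begin{proof}
Put $f_i=\lim f_{i,n}$ for $g<i\leq h$. These elements still have the form \eqref{eq:f}, and $\T^\square_\infty$ is a quotient of
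\[
R=P/(f_{g+1},\dots,f_h).
\]

Let $z:R_\loc\to B$ be a near point, and give $X_1,\dots,X_g$ values in $p^NB$. For $i>g$ write $X_i=p^{N-C}X_i'$. Since $N=2C+1$, \eqref{eq:f} shows that $p^{-N}f_i=X'_i-F_i(X')$, where $F_i$ is a restricted power series over $B$ which is constant modulo $p$. By the contraction principle, the equations $f_i=0$ have a unique solution with $X'_i\in B$. We call the resulting map $R\to B$ an \emph{extension} of $z$. Taking $X_j=p^Nw_j$ for $j\leq g$ gives the universal extension
\[
\hat z:R\longrightarrow B\langle w_1,\dots,w_g\rangle.
\]
By uniqueness, every extension of every specialization of $z$ factors through $\hat z$.

At an extension of a generic near $\cO$-point, the matrix $(\partial f_i/\partial X_k)_{i,k>g}$ is congruent to the scalar $p^C$ modulo $p^N$. So it is invertible over $E$. By Lemma~\ref{lem:reg}, the local ring of $R$ at such a point is regular, of dimension
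\[
1+3|S|+d+g=e+4+4|S|.
\]
In particular such a point lies on only one irreducible component of $\Spec R$.

The point $y_\infty$ is an extension of $y$. Let $\fP$ be the minimal prime of $R$ below it. By Lemma~\ref{lem:frame}, $R$ and $\T_\infty^\square$ have the same local ring at $y_\infty$. Hence $\fP$ contains the kernel of $R\to\T_\infty^\square$.

Let $\mathcal C$ be the class of near points $z$ with $\hat z(\fP)=0$. It is stable under specialization, and it satisfies condition (b) of Lemma~\ref{lem:paths}. Suppose that $B$ is a domain, and that $z$ specializes to a generic $\cO$-point which has an extension $z'$ with $z'(\fP)=0$. Then $\ker\hat z$ is a prime contained in $\ker z'$. The only minimal prime contained in $\ker z'$ is $\fP$, so $\fP\subset\ker\hat z$. This proves condition (a). Taking $z=y$ and $z'=y_\infty$, it also proves that $y\in\mathcal C$.

By Lemma~\ref{lem:paths}, $\tilde x\in\mathcal C$. The limit of the $\tilde x_n$ is an extension of $\tilde x$. So it kills $\fP$, and it factors through $\T_\infty^\square$. It follows that $\tilde x_n\bmod p^m$ factors through $\T_n^\square$ for most $n$.
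\end{proof}

%======================================================================
\section{Classicality and the proof of Theorem~\ref{thm:A}}\label{sec:class}

\subsection{A $p$-adic form of weight one}
For a sufficiently small tame level $K\subset\GL_2(\A_L^{\infty,p})$, let $\cS(K,m)$ be the module of Katz $p$-adic cusp forms of parallel weight one over $\overline\Z_p/p^m$. These are the cuspidal sections of the determinant of the Hodge bundle on the ordinary locus of the Hilbert modular scheme of level $K\cdot\GL_2(\cO_{L,p})$. All units of $L$ have norm $1$, because $\omega$ is totally odd and unramified at all finite places, so this bundle is defined for the group $\GL_2$.

Let $K(\fn)$ be the group of matrices which are upper unipotent modulo $\fn$. It is sufficiently small if $v_a\mid\fn$. We use the following standard facts; see \cite{Kat78}, \cite[Chapter~4]{Hid04} and \cite{AG05}.
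\begin{enumerate}[label=(K\arabic*)]
\item\label{K1} The group $\GL_2(\A_L^{\infty,p})$ acts on $\varinjlim_K\cS(K,m)$, with $K$-invariants $\cS(K,m)$. We normalize the action so that $T_w$ and $U_w$ are the double coset operators of $\diag(\varpi_w,1)$. Let $S_w$ be the action of the central element $\varpi_w$.
\item\label{K2} A cusp form $\varphi$ of level $K(\fn)$ is determined by its Fourier coefficients $a(b,\varphi)$, where $b$ runs through the integral finite ideles. The Hecke operators act on them by the usual formulas. In particular $U_w$ replaces $b$ by $b\varpi_w$, and $\diag(u,1)$ replaces $b$ by $bu$ for a unit $u$. For $w\nmid p\fn$ we have $\diag(1,\varpi_w)=q_wS_wV_w$, where $V_w$ replaces $b$ by $b\varpi_w^{-1}$. For $v\mid p$, the operators $U_v$ and $V_v$ preserve $p$-adic forms.
\item\label{K3} A classical cusp form of weight two, of tame level $K(\fn)$ and level $U_1(p^j)$ at $p$, with Fourier coefficients in $\overline\Z_p$, is an integral function on the Igusa tower. Property \ref{K2} applies to such functions modulo $p^m$. If $\zeta\in\cO_L$ is totally positive, prime to $p$ and congruent to $1$ modulo $\fn$, then $\zeta\in\cO_{L,p}^\times$ acts on them as $\Nm(\zeta)^2S_{(\zeta)}$. The forms of weight one are the functions on which every such $\zeta$ acts by $\Nm(\zeta)$.
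\end{enumerate}

Define coefficients $a(\mathfrak b)$ by the formal identity
\[
\sum_{\mathfrak b}a(\mathfrak b)[\mathfrak b]=\prod_{w\notin S\setminus\Sigma_p}\det\big(1-\rho(\Frob_w)[w]\big)^{-1}.
\]
The product includes the places above $p$. Let $f$ be the formal Fourier expansion with $a(b,f)=a(b\cO_L)$, and put $\fn=\prod_{v\in S\setminus\Sigma_p}v^4$.

\begin{proposition}\label{prop:padic}
$f$ is the expansion of an element of $\big(\varprojlim_m\cS(K(\fn),m)\big)[1/p]$.
\end{proposition}

\begin{proof}
We have $\tO[1/p]=\bigotimes_{v\mid p}E[u_v]/(u_v^2-a(v)u_v+1)$. The sequence $a(v^i)$ satisfies the same linear recursion as the powers of $u_v$. So there are an integer $c'$ and an $\cO$-linear map $\tO\to\cO$ sending $\prod_vu_v^{i_v}$ to $p^{c'}\prod_va(v^{i_v})$ for all $i_v\geq0$. Fix $m$, and take $n$ as in Theorem~\ref{thm:promod}. By composition we obtain a continuous linear form $\theta:\T_n\to\cO/p^m$.

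By continuity, $\theta$ factors through the quotient of $\T_n$ which acts faithfully on $M_n\otimes_\Lambda\Lambda_j$, for some $j$. This quotient is free over $\cO$, so $\theta$ lifts to an $\cO$-valued linear form on it. By the Jacquet--Langlands correspondence, this quotient also acts faithfully on a space of classical Hilbert cusp forms of weight two. At $v\in S\setminus\Sigma_p$ the local components have conductor dividing $v^2$. There we choose the vector of level $v^4$ whose Kirillov function is the characteristic function of the units.

Let $T(b)$ be the Hecke operator with $a(1,T(b)\,\cdot)=a(b,\cdot)$. On our space it vanishes unless $b$ is prime to $\fn$, in which case it lies in the image of $\mathcal H_n$. The duality between cusp forms and Hecke operators therefore gives a classical form of tame level $K(\fn\prod_{w\in Q_n}w)$, with integral coefficients, whose reduction $\varphi$ modulo $p^m$ satisfies $a(b,\varphi)=\theta(T(b))$.

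By \ref{K2}, the centre acts on $\varphi$ through $\eta^{-1}=\omega\varepsilon^{-1}$. So $\varphi$ has weight one, by \ref{K3}. Likewise $\Delta_n$ fixes $\varphi$, so $\varphi$ has Iwahori level at each $w\in Q_n$, and $U_w\varphi=\alpha_w\varphi$. Its expansion is
\[
p^{c'}\prod_{w\in Q_n}(1-\beta_wV_w)f.
\]

We remove the places $w\in Q_n$ from the level, one at a time. Put $\iota=\mat01{\varpi_w}0$. The trace of $\iota\varphi$ to maximal level at $w$ is
\[
\varphi'=\iota\varphi+U_w\varphi=\iota\varphi+\alpha_w\varphi.
\]
We have $\iota^2=S_w$, which acts by $\alpha_w\beta_w/q_w$. Since $\varphi'$ has maximal level at $w$, we also have $\iota\varphi'=\diag(1,\varpi_w)\varphi'=\alpha_w\beta_wV_w\varphi'$. Applying $\iota$ to the displayed formula and eliminating $\iota\varphi$ gives
\[
(1-\beta_wV_w)\varphi'=(\alpha_w-\beta_w/q_w)\varphi.
\]
The operator $1-\beta_wV_w$ is injective on formal expansions. So the expansion of $\varphi'$ is obtained from that of $\varphi$ by replacing the factor $1-\beta_wV_w$ with the scalar $\alpha_w-\beta_w/q_w$. This scalar divides $p^c$, by \ref{Q1}.

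After $e$ steps we find that $p^{c'+ec}f\bmod p^m$ is the expansion of an element of $\cS(K(\fn),m)$. The exponent $c'+ec$ does not depend on $m$, and these elements are compatible by \ref{K2}.
\end{proof}

\subsection{Classicality}
Let $X_j$ be the Berkovich space over $\C_p$ of the minimal compactification of the Hilbert modular variety of tame level $K(\fn)$ and principal level $p^j$. Put $X_\infty=\varprojlim_jX_j$, a compact space with an action of $\GL_2(L_p)$. By a \emph{section} we mean a section of the direct limit of the pullbacks to $X_\infty$ of the bundles of weight one on the $X_j$. Over a compact subset, a section comes from some finite level.

Let $\mathcal F=\prod_\sigma\PP^1$ be the flag variety over $\C_p$, where $\sigma$ runs through the embeddings $L\to\C_p$, and let $z_\sigma$ be the standard coordinates. It contains $\PP^1(L_p)=\prod_{v\mid p}\PP^1(L_v)$. We use two properties of the Hodge--Tate period map. They are proved for Siegel varieties in \cite[\S III.3]{Sch15}; see \cite[\S IV.1]{Sch15} and \cite{BHW23} for the passage to Hilbert modular varieties.
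\begin{enumerate}[label=(P\arabic*)]
\item\label{P1} There is a continuous $\GL_2(L_p)$-equivariant map $\pi_\HT:X_\infty\to\mathcal F$. The preimage of $\PP^1(L_p)$ is the ordinary locus, including the cusps.
\item\label{P2} Let $\mathcal W$ be a closed polydisc in the coordinates $z_\sigma$. For large $j$, $\pi_\HT^{-1}(\mathcal W)$ is the preimage of an affinoid domain of $X_j$. The $z_\sigma$ are uniform limits of analytic functions on these affinoids.
\end{enumerate}
A section \emph{over} an open subset of $\mathcal F$ means a section on its preimage.

\begin{lemma}\label{lem:identity}
Let $\Omega=\prod_\sigma(\PP^1\setminus K_\sigma)$, where each $K_\sigma\subset\PP^1(\C_p)$ is compact and contains $\infty$. A section over $\Omega$ which vanishes over a neighbourhood of a $\C_p$-point is zero.
\end{lemma}

\begin{proof}
The set $\Omega$ is exhausted by products $\mathcal W$ of closed discs with finitely many open discs removed. We may assume that $\mathcal W$ contains a small polydisc, centred at the given point $z_0$, over which the section vanishes. Choose a closed polydisc containing $\mathcal W$ in its interior, and let $Y'\subset X_j$ be the corresponding affinoid. For large $j$, \ref{P2} gives functions $z'_\sigma$ on $Y'$ which differ from the $z_\sigma$ by less than all the radii involved.

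Then $Y=z'^{-1}(\mathcal W)$ is an affinoid whose preimage in $X_\infty$ is $\pi_\HT^{-1}(\mathcal W)$. We may assume that our section comes from $Y$. The affinoid $Y$ lies in the interior of $Y'$, and $X_j$ has no boundary. So $z':Y\to\mathcal W$ is a morphism of affinoids without boundary, and it is therefore finite \cite[Proposition~2.5.8 and Corollary~2.5.13]{Ber90}. Both spaces have pure dimension $d$, and $\mathcal W$ is irreducible. So every irreducible component of $Y$ maps onto $\mathcal W$. It contains a point above $z_0$, near which the section vanishes. As $Y$ is normal, the section vanishes on $Y$.
\end{proof}

The next statement is a case of the classicality criterion of Pilloni and Stroh \cite{PS16}. The inequality $[L_v:\Q_p]\leq q_v$ of Proposition~\ref{prop:approx} allows a short proof, using the dynamics of $U_v$ on the flag variety as in \cite{BP21}.

\begin{theorem}\label{thm:class}
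Let $f$ be a $p$-adic cusp form of weight one and tame level $K(\fn)$. Suppose that for every $v\mid p$ we have $U_vf+V_vf=a_vf$ with $a_v\in\cO$. Then $f$ is classical.
\end{theorem}

\begin{proof}
As $U_vV_v=1$, we have $(U_v^2-a_vU_v+1)f=0$. So $f$ generates a finite-dimensional space $\mathcal N$ under the $U_v$, on which they have unit eigenvalues. This space contains
\[
f'=\prod_{v\mid p}V_vf=\prod_{v\mid p}(a_v-U_v)f.
\]

\emph{Overconvergence.} Let $\mathcal V$ be the Banach space of $p$-adic cusp forms of weight one. The operator $U_p$ has norm at most $1$ on it. Let $\mathcal V^\dagger$ be the Banach space of cusp forms on a small strict affinoid neighbourhood of the ordinary locus. It is dense in $\mathcal V$, and $U_p$ acts compactly on it \cite{KL05}. So $\mathcal V^\dagger$ is the sum of a finite-dimensional stable subspace $\mathcal V_0$ and a subspace on which $U_p^n\to0$. Let $\varphi\in\mathcal N$. Then $U_p^{n!}\varphi\to\varphi$. Applying $U_p^{n!}$ to approximations of $\varphi$ in $\mathcal V^\dagger$, we see that $\varphi$ lies in the closure of $\mathcal V_0$ in $\mathcal V$. Hence $\mathcal N\subset\mathcal V_0$.

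By \ref{P1} and compactness, the elements of $\mathcal N$ define $\GL_2(\cO_{L,p})$-invariant sections over a common neighbourhood of $\PP^1(L_p)$.

\emph{Extension.} Let $B_0\subset\PP^1(L_p)$ be the set where $|z_v|>1$ for all $v$. Above $B_0$, the canonical subgroup at each $v$ is spanned by the first basis vector. Up to nonzero constants, $V_v$ is evaluation on the quotient by this subgroup, and $U_v$ is the sum over the quotients by its complements. Put $\varpi=(\varpi_v)_{v\mid p}$ and $U=\prod_vU_v$. Near $B_0$, and up to nonzero constants, we thus have
\[
f'(z)=f(\varpi z),\qquad(U^n\varphi)(z)=\sum_{a\in\cO_{L,p}/\varpi^n}\varphi\Big(\frac{z-a}{\varpi^n}\Big),
\]
where substitutions denote pullback by the corresponding elements of $\GL_2(L_p)$.

Apply the second formula to $\varphi=U^{-n}f'\in\mathcal N$. Suppose that $z$ ranges over a compact set on which $z_\sigma\notin\sigma(\cO_{L,p})$ for all $\sigma$. Then all coordinates of $(z-a)/\varpi^n$ tend to $\infty$, uniformly in $z$ and $a$. So the right side is defined there for large $n$. It does not depend on $n$, because the formula for $U$ holds for all of $\mathcal N$ on one neighbourhood of $B_0$. This extends $f'$. By the first formula, we obtain a section $\tilde f$ over
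\[
\Omega=\{z\in\mathcal F:\ z_\sigma\notin\sigma(\varpi\cO_{L,p})\text{ for all }\sigma\}
\]
which agrees with $f$ near $\varpi B_0=\Omega\cap\PP^1(L_p)$.

\emph{Gluing.} For $k\in\GL_2(\cO_{L,p})$, the translate $k\tilde f$ is a section over $k\Omega$ which agrees with $f$ near $k\Omega\cap\PP^1(L_p)$. The set $k\Omega$ is described by choosing, for each $v\mid p$, one of the $q_v+1$ residue discs $D_v$ of $\PP^1(L_v)$, and requiring $z_\sigma\notin\sigma(D_v)$ for all $\sigma$ above $v$. Every choice of discs occurs. Since $q_v+1\geq3$, any two of these sets have a point of $\PP^1(L_p)$ in common. By Lemma~\ref{lem:identity}, applied after a translation by $\GL_2(\cO_{L,p})$, the sections $k\tilde f$ agree on the overlaps.

The sets $k\Omega$ cover $\mathcal F$. Indeed, given $z$, each of the $[L_v:\Q_p]\leq q_v$ embeddings above $v$ excludes at most one of the $q_v+1$ choices for $D_v$. We thus obtain a section on all of $X_\infty$ which extends $f$. It comes from some $X_j$, and it is algebraic by GAGA.
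\end{proof}

\subsection{Proof of Theorem~\ref{thm:A}}
Suppose that $\rho$ has infinite image, and let $f$ be the $p$-adic form of Proposition~\ref{prop:padic}. For $v\mid p$ we have $\det\rho(\Frob_v)=1$, so $U_vf+V_vf=a(v)f$. By Theorem~\ref{thm:class}, $f$ is a classical cusp form of parallel weight one over $L$. It is nonzero, and $T_wf=\tr\rho(\Frob_w)f$ for $w\notin S$. By \cite{RT83,Wil88}, there is a representation of $G_L$ with finite image and these Frobenius traces. The representation $\rho|_{G_L}$ is irreducible by Lemma~\ref{lem:Lie}, so the two are isomorphic. This is a contradiction.

Thus $\rho$ has finite image. If it is irreducible, it is a totally odd irreducible two-dimensional Artin representation of $G_F$. Every such representation is attached to a cuspidal Hilbert newform of parallel weight one, by \cite{PS16}. \qed

%======================================================================
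\section{Two applications of Theorem~\ref{thm:A}}\label{sec:app}

\begin{corollary}\label{cor:HT}
Let $\rho:G_F\to\GL_2(\overline\Q_p)$ be continuous and irreducible, and assume \textup{(F)} and \textup{(T)}. Suppose that $\rho$ is Hodge--Tate above $p$, and that its two Hodge--Tate numbers are equal at each embedding $F\to\overline\Q_p$. Then a Tate twist of $\rho$ has finite image and is attached to a Hilbert newform of parallel weight one. In particular $\rho$ is de Rham and comes from geometry.
\end{corollary}

\begin{proof}
The determinant is a Hodge--Tate character of a totally real field, so its weight does not depend on the embedding. Hence all Hodge--Tate numbers of $\rho$ are equal to one integer. After a Tate twist they are zero. Then (U) holds by \cite{Sen73}, and Theorem~\ref{thm:A} applies.
\end{proof}

\begin{corollary}\label{cor:Lie}
Let $K/F$ be an infinite Galois extension, ramified at finitely many places and with finite inertia groups above $p$. Suppose that $\Gal(K/F)$ is a $p$-adic Lie group of dimension at most three. Then some complex conjugation centralizes an open subgroup of $\Gal(K/F)$.
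\end{corollary}

\begin{proof}
As in Lemma~\ref{lem:Lie}, the Lie algebra is perfect, so it is a form of $\mathfrak{sl}_2$. The adjoint action gives a representation $G_F\to\mathrm{PGL}_2(\overline\Q_p)$ with infinite image. By Tate's theorem it lifts to a continuous representation $\rho:G_F\to\GL_2(\overline\Q_p)$. A continuous character is a square up to a character of finite order, so after a twist $\det\rho$ has finite order.

The inertia groups at the places above $p$, and at the places unramified in $K$, then have finite image under $\rho$. This gives (U). It also gives (F), because the image of $\rho$ has a torsion-free open normal subgroup. By Theorem~\ref{thm:A}, condition (T) fails. So some complex conjugation has scalar image under $\rho$. It acts trivially on the Lie algebra, and therefore centralizes an open subgroup.
\end{proof}

%======================================================================
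\end{document}
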